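\documentclass{amsart}
\usepackage{amsfonts,amssymb}
\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\numberwithin{equation}{section}

\newcommand{\bbS}{{\mathbb S}}
\newcommand{\bbR}{{\mathbb R}}
\newcommand{\bbC}{{\mathbb C}}
\newcommand{\bbZ}{{\mathbb Z}}
\newcommand{\bbP}{{\mathbb P}}
\newcommand{\cO}{{\mathcal O}}
\newcommand{\cC}{{\mathcal C}}
\newcommand{\Pic}{\operatorname{Pic}}
\begin{document}

\title[Real-analytic SYZ fibrations]{Focus-focus singularities and real-analytic SYZ fibrations}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
For every $n \geq 3$ we construct two Calabi-Yau manifolds with holonomy $SU(n)$ which carry
dual Lagrangian torus fibrations over the $n$-sphere. Both fibrations are real-analytic
integrable systems on the whole manifold, singular fibers included. Their discriminant has
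codimension two, their generic singularities are of focus-focus type, and their action
variables are Legendre transforms of each other. For large $n$, any given plane curve
singularity produces a higher-corank singularity of these systems.
\end{abstract}
\maketitle

\section{Introduction}

Strominger, Yau and Zaslow \cite{SYZ} predicted that mirror Calabi-Yau manifolds carry dual
fibrations by special Lagrangian tori. A smooth Lagrangian fibration is an integrable
Hamiltonian system. At the end of his note on degenerate focus-focus singularities, Zung
\cite[\S 6.5]{ZungII} proposed to study SYZ fibrations in this way, as systems with
focus-focus singularities in corank 2 and with some unknown degenerate relatives of them in
higher corank. Recall that a singular point of corank $2r$ is {\it nondegenerate of
focus-focus type} if the Hessians of the first integrals, on the reduced symplectic space
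$\bbR^{4r}$, span the same space as $r$ pairs $x_1y_1 + x_2y_2,\ x_1y_2 - x_2y_1$ in disjoint
sets of symplectic coordinates. The monodromy of such singularities was computed in
\cite{ZungI}.

For K3 surfaces this picture is correct, by hyperk\"ahler rotation. For manifolds with
holonomy $SU(n)$, $n \geq 3$, later work has mostly moved away from integrable systems. The
dual fibrations of Gross \cite{Gross} are topological, and the Lagrangian fibrations of Ruan
\cite{Ruan} are piecewise smooth. Joyce \cite{Joyce} argued that special Lagrangian
fibrations are in general not smooth and have a discriminant of codimension one.
Casta\~no-Bernard and Matessi \cite{CBM} obtained smooth Lagrangian fibrations in dimension
$n=3$ when there is no negative vertex, and piecewise smooth ones otherwise. Evans and Mauri
\cite{EvMa} gave a continuous model of the negative vertex with a discriminant of
codimension two.

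In this paper we show that Zung's picture is realized in every dimension, in the
real-analytic category, and on both sides of the duality. To our knowledge no real-analytic
example with holonomy $SU(n)$, $n \geq 3$, was known before. We do not prove that the fibers
are special.

\begin{defn}
\label{defn:syz}
Let $(X,\omega)$ be a compact K\"ahler manifold of complex dimension $n$, with $\omega$
real-analytic. A real-analytic map $F : X \to \bbS^n$ is called an {\it analytic SYZ
system} if there are closed semialgebraic sets $\Delta' \subset \Delta \subset \bbS^n$, of
codimension at least 3 and 2 respectively, such that: \\
a) Each fiber of $F$ is connected and is a finite union of isotropic submanifolds. \\
b) Over $\bbS^n \setminus \Delta$, $F$ is a submersion whose fibers are Lagrangian tori. \\
c) Over $\Delta \setminus \Delta'$, each singular point of $F$ is nondegenerate of
focus-focus type and has corank 2. \\
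d) $F$ has a real-analytic Lagrangian section defined on all of $\bbS^n$.
\end{defn}

{\it Remark.} In any chart of $\bbS^n$ the components of $F$ are $n$ Poisson-commuting
analytic functions, independent almost everywhere.

\begin{thm}
\label{thm:main}
For every $n \geq 3$ there are two analytic SYZ systems $F^\pm : (X^\pm,\omega^\pm) \to
\bbS^n$, with the same set $\Delta$, such that: \\
a) $X^+$ and $X^-$ are projective manifolds with trivial canonical bundle, and their
Ricci-flat K\"ahler metrics have holonomy exactly $SU(n)$. \\
b) $X^-$ is simply connected. The group $\pi_1(X^+)$ has order at most 2, and is trivial if
$n$ is even.
\end{thm}

\begin{thm}
\label{thm:dual}
These two systems are dual to each other: \\
a) For $b \notin \Delta$ there is a perfect, monodromy-invariant pairing between the
first integral homology groups $L^+_b$ and $L^-_b$ of the two fibers over $b$. \\
b) If $(x_i)$ and $(y_i)$ are the local action variables of $F^+$ and $F^-$ given by dual
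bases of $L^+_b$ and $L^-_b$, then $y_i = \partial \varphi/\partial x_i$ for an analytic
function $\varphi$ with positive definite Hessian. The Riemannian metric $\sum dx_i\, dy_i$
is defined globally on $\bbS^n \setminus \Delta$.
\end{thm}

Both systems are built from one family of complex curves $C_b$, $b \in \bbS^n$, of arithmetic
genus $n$. Each $C_b$ has an antiholomorphic involution $\sigma$ {\it without fixed points},
and $C_b$ is singular if and only if $b \in \Delta$. For $b \notin \Delta$ the lattices
$L^\pm_b$ are sublattices of $H_1(C_b,\bbZ)$, whose intersection form we denote by
$\langle\, ,\rangle$. The singularities of the systems can be read off from those of the curves.

\begin{thm}
\label{thm:sing}
a) If $C_b$ has only nodes, then all singular points of $F^\pm$ over $b$ are nondegenerate of
focus-focus type. Near a point of $\Delta \setminus \Delta'$ the monodromy of $L^\pm$
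around $\Delta$ is, for a suitable orientation of the loop,
\begin{equation}
\label{eqn:monodromy}
\gamma \mapsto \gamma + \langle \gamma,\delta \rangle (\delta \pm \sigma\delta),
\end{equation}
where $\delta$ is the vanishing cycle of one of the two nodes. \\
b) Fix an isolated plane curve singularity. Let $W$ be the first homology of its Milnor fiber
modulo the radical of the intersection form, and let $\Gamma \subset GL(W)$ be its monodromy
group. If $n$ is large enough, there is a point $b \in \Delta$ such that $W$ is an invariant
subquotient of $L^\pm$ near $b$, on which the local monodromy group of $F^\pm$ at $b$ acts as
$\Gamma$.
\end{thm}

For the cusp we have $\Gamma = SL(2,\bbZ)$. Thus singular fibers with non-solvable local
monodromy occur in SYZ systems, in contrast with the unipotent models of \cite{Gross}.

{\it Example.} For $n=3$, take a very general real quartic surface in $\bbP^3$ without real
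points, and let $C_b$ run over its real plane sections. Over a smooth section, the fiber
of $F^+$ is the identity component of the real Jacobian of $C_b$. The fiber of $F^-$ is the
identity component of the group of flat unitary line bundles on the non-orientable surface
$C_b/\sigma$.

Our systems are real forms of the holomorphic integrable system of Mukai and Beauville
\cite{Mukai,BeK3}. The idea that an antiholomorphic involution of a hyperk\"ahler integrable
system gives a real integrable system on a K\"ahler manifold appears in the work of Baraglia
and Schaposnik \cite{BaSc} on Higgs bundles; see \cite{FJM} for involutions on moduli spaces
of sheaves on K3 surfaces. Real compactified Jacobians on K3 surfaces were used in
\cite{KhRa} to count real curves. The Legendre transform in SYZ duality is due to Hitchin
\cite{Hitchin}. Calabi-Yau manifolds of high dimension were obtained from Enriques surfaces,
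in other ways, in \cite{OgSc,Sacca}. What we add is the following. The absence of real points
pushes the discriminant into codimension two. The two natural real forms are exactly dual,
once one of them is replaced by a covering. Finally, the fibration itself forces the holonomy
to be $SU(n)$.

Section \ref{section:curves} prepares the family of curves, and Section \ref{section:systems}
constructs the integrable systems. Theorems \ref{thm:main}, \ref{thm:dual} and \ref{thm:sing}
are proved in Sections \ref{section:holonomy}, \ref{section:duality} and
\ref{section:singularities} respectively. Section \ref{section:remarks} contains some remarks
and says what is left open.

\section{Real curves without real points}
\label{section:curves}

If $\sigma$ is an antiholomorphic involution and $E$ is a coherent sheaf, we write $\bar E$
for the coherent sheaf $\overline{\sigma^*E}$.

\begin{lem}
\label{lem:K3}
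For every $n \geq 3$ there are a K3 surface $S$, an antiholomorphic involution $\sigma$ of $S$
without fixed points, and an ample line bundle $H$, such that $\Pic(S) = \bbZ H$, $H^2 = 2n-2$,
and $\sigma$ lifts to an antiholomorphic, fiberwise antilinear involution of $H$.
\end{lem}

{\it Proof}. On the K3 lattice $U^{\oplus 3} \oplus E_8(-1)^{\oplus 2}$ consider the involution
$$
\rho(u_0,u_1,u_2,v_1,v_2) = (-u_0,u_2,u_1,v_2,v_1).
$$
Its invariant lattice is $U(2) \oplus E_8(-2)$, of signature $(1,9)$. Its anti-invariant
lattice has signature $(2,10)$. Let $e,e'$ be the standard basis of $U$. If $n$ is even, put
$h = (e + (n-1)e',0,0,0,0)$. If $n$ is odd, put $h = x - \rho x$, where
$x = (0,e + \frac{n-1}{2}e',0,0,0)$. In both cases $h$ is primitive, $\rho h = -h$ and
$h^2 = 2n-2$.

Choose real vectors $w_\pm$ with $\rho w_\pm = \pm w_\pm$, $w_- \cdot h = 0$ and
$w_+^2 = w_-^2 > 0$. For a very general choice, the lattice vectors orthogonal to both of
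them are the multiples of $h$. The period map is surjective, so there is a marked K3 surface
$S$ with period $w_+ + iw_-$. Its Picard group is $\bbZ h$, and we may assume that $h$ is the
class of an ample line bundle $H$. Since $\rho$ conjugates the period and sends $h$ to $-h$,
the Torelli theorem (see \cite{Huy}), applied to $S$ and its complex conjugate, shows that
$\rho$ is induced by an antiholomorphic involution $\sigma$. By Nikulin's classification
\cite[\S 3.10]{Nikulin}, a real K3 surface with invariant lattice $U(2) \oplus E_8(-2)$ has
no real points.

We have $\bar H \cong H$, so $\sigma$ has an antiholomorphic, fiberwise antilinear lift
$\tilde\sigma$ to $H$. Its square is a constant $c$, which is real since it commutes with
$\tilde\sigma$. It suffices to show that $c > 0$. If $n$ is even, then $\tilde\sigma$ acts
antilinearly on $H^0(S,H)$, which has odd dimension $n+1$, and so $c > 0$. If $n$ is odd, let
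$P$ be a smooth line bundle with $c_1(P) = x$. As a smooth bundle, $H$ is
$P \otimes \overline{\sigma^*P}$, which has an obvious antilinear involution $\sigma_0$. Since
$S$ is simply connected, $\tilde\sigma = e^u \sigma_0$ for a smooth function $u$, and then
$c = \exp(u + \bar u \circ \sigma)$. The imaginary part of the exponent is constant and is odd
under $\sigma$. Hence it vanishes, and $c > 0$. $\diamondsuit$ \\

Fix such a surface. Put $V = H^0(S,H)$, let $V_\bbR$ be the space of real sections, and let
$\bbS^n$ be its unit sphere. It is a double cover of the real part $\bbR\bbP^n$ of
$|H| = \bbP^n$. For $b \in \bbS^n$ let $C_b$ be the zero set of $b$. Because $H$ generates
$\Pic(S)$, all curves in $|H|$ are reduced and irreducible. They have arithmetic genus $n$. We
will use two known facts.

\smallskip
(A) \cite{Knutsen} Since $\Pic(S) = \bbZ H$, the space $V$ maps onto the sections of $H$ on any
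finite subscheme of length $k+1$, provided that $4k \leq 2n-2$. This applies in particular
to $k=1$.

\smallskip
(B) \cite[\S 4]{DeSe} The curves in $|H|$ of geometric genus $g$ form a set of dimension at
most $g$. If $g \geq 1$, those among them whose normalization map is not an immersion form a
set of dimension at most $g-1$.

\smallskip
Let $\Delta \subset \bbS^n$ be the set of $b$ for which $C_b$ is singular. Let $\Delta'$ be the
closure of the set of those $b \in \Delta$ for which the singularities of $C_b$ are not exactly
two nodes.

\begin{lem}
\label{lem:Delta}
$\dim \Delta \leq n-2$ and $\dim \Delta' \leq n-3$.
\end{lem}

{\it Proof}. Since $\sigma$ has no fixed points, the singular points of $C_b$ come in
conjugate pairs. So the geometric genus of a singular $C_b$ is either at most $n-4$, or equal
to $n-2 \geq 1$. In the second case $C_b$ has two nodes or two ordinary cusps. Now apply (B),
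noting that the real part of a complex algebraic set of dimension $d$ has real dimension at
most $d$. $\diamondsuit$ \\

For a smooth curve $C = C_b$ put $\Lambda = H_1(C,\bbZ)$ and
$\Lambda^\pm = \{\gamma \in \Lambda : \sigma\gamma = \pm\gamma\}$.

\begin{lem}
\label{lem:lattice}
The sublattices $\Lambda^\pm$ are primitive, isotropic and of rank $n$. The groups
$\Lambda^\pm/(1 \pm \sigma)\Lambda$ are trivial if $n$ is even, and have order 2 if $n$ is odd.
\end{lem}

{\it Proof}. The curve $C$ is the orientation cover of the non-orientable surface
$K = C/\sigma$, whose Euler characteristic is $1-n$. If $n$ is even, $K$ is the connected sum
of an orientable surface and $\bbR\bbP^2$. Then $\Lambda = A \oplus \sigma A$, where $A$ is the
homology of the orientable summand. If $n$ is odd, $K$ is the connected sum of an orientable
surface and a Klein bottle. Then $\Lambda = A \oplus \sigma A \oplus \bbZ^2$, with $\sigma$
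acting on $\bbZ^2$ by ${\rm diag}(1,-1)$. Finally, $\Lambda^\pm$ are isotropic because $\sigma$
reverses the intersection form. $\diamondsuit$

\section{The two integrable systems}
\label{section:systems}

Let $M$ be the space of pairs $(C,E)$, where $C \in |H|$ and $E$ is a torsion-free sheaf of
rank 1 and degree 0 on $C$. Let $f : M \to \bbP^n$ be the projection. We recall the following
facts.

\smallskip
(C) \cite{Mukai,BeK3,Yoshioka} $M$ is a projective irreducible holomorphic symplectic manifold
of complex dimension $2n$. Its symplectic form $\Omega$ vanishes on the regular fibers
$\Pic^0(C)$ of $f$.

\smallskip
(D) \cite{AIK,AlKl} Each fiber of $f$ is irreducible of dimension $n$. The line bundles form
a dense open subset of it, along which $f$ is a submersion. The curves being Gorenstein, the
map $E \mapsto E^\vee = {\mathcal Hom}(E,\cO_C)$ preserves flat families of torsion-free sheaves
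of rank 1, changes the sign of the degree, and is an involution.

\smallskip
(E) \cite{CKV} Let $C$ be nodal, and let $E$ fail to be locally free exactly at the nodes
$p_1,\dots,p_d$. Let $t_j$ be the smoothing parameter of $p_j$, a function on $\bbP^n$ near
$C$. Then near $(C,E)$ the space $M$ is given in $\bbP^n \times \bbC^{2d} \times \bbC^{n-d}$ by
the equations $u_jv_j = t_j$, $1 \leq j \leq d$, where $u_j,v_j$ are the coordinates on
$\bbC^{2d}$.

\smallskip
The zero section $C \mapsto \cO_C$ is Lagrangian, because $\bbP^n$ has no nonzero holomorphic
2-form. The holomorphic involution $E \mapsto E^\vee$ fixes it and acts by $-1$ on the regular
fibers. So this involution sends $\Omega$ to $-\Omega$. Define two antiholomorphic
involutions of $M$ by
$$
\sigma_+(E) = \bar E, \qquad \sigma_-(E) = \bar E^\vee .
$$
Both cover the real structure of $\bbP^n$. Multiplying $\Omega$ by a constant, we can arrange
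that $\sigma_\pm^*\Omega = \pm \bar\Omega$. Put
$$
\omega^+ = {\rm Re}\, \Omega, \qquad \omega^- = {\rm Im}\, \Omega .
$$
For a smooth real curve $C$, the Abel-Jacobi map identifies $\Pic^0(C)$ with
$\Lambda_\bbR/\Lambda$, and $\sigma_\pm$ acts on it by $\pm\sigma$. The identity component of
the fixed set is the torus $T^\pm = \Lambda^\pm_\bbR/\Lambda^\pm$.

The fixed set of $\sigma_\pm$ is a compact real algebraic manifold of dimension $2n$. Let
$Z^\pm$ be its connected component which contains the real part of the zero section. Put
$$
Y^\pm = Z^\pm \times_{\bbR\bbP^n} \bbS^n ,
$$
and let $F^\pm : Y^\pm \to \bbS^n$ be the projection.

\begin{prop}
\label{prop:system}
$Z^\pm$ has a complex structure for which $\omega^\pm$ is a K\"ahler form, and
$F^\pm : (Y^\pm,\omega^\pm) \to \bbS^n$ is an analytic SYZ system with regular fibers $T^\pm$.
Moreover $c_1(Y^\pm) = 0$ in $H^2(Y^\pm,\bbZ)$. If $n$ is even, $Z^\pm$ is the whole fixed set of
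$\sigma_\pm$.
\end{prop}

{\it Proof}. We drop the sign $\pm$ and write $\tau$ for $\sigma_\pm$. In the minus case we
replace $\Omega$ by $-i\Omega$, so that $\tau^*\Omega = \bar\Omega$ and
$\omega = {\rm Re}\,\Omega$ in both cases.

{\it Step 1: the K\"ahler structure.} If $\kappa$ is a K\"ahler class on $M$, so is
$\kappa - \tau^*\kappa$. The Ricci-flat metric in this class is unique, hence invariant under
$\tau$. It is real-analytic and hyperk\"ahler. After rescaling it, we have complex structures
$I,J,K$, where $I$ is the original one and $\Omega = \omega_J + i\omega_K$. The isometry $\tau$
preserves $\omega_J$ and reverses $\omega_I$ and $\omega_K$. So $\tau$ is holomorphic for $J$,
and it reverses the holomorphic symplectic form $\Omega_J = \omega_K + i\omega_I$ of $(M,J)$.
Therefore $Z$ is a complex submanifold of $(M,J)$, Lagrangian for $\Omega_J$, with K\"ahler form
$\omega_J = \omega$.

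{\it Step 2: the fibers.} At a line bundle $f$ is a submersion, hence so is $F$. By
continuity $\Omega$ vanishes on $\ker df$ at such points. Line bundles are dense in each fiber
of $f$, so all strata of a Whitney stratification of this fiber are isotropic. It follows
that each fiber of $F$ is a finite union of isotropic submanifolds.

By Lemma \ref{lem:Delta}, the part of the fixed set of $\tau$ which lies over singular curves
has dimension at most $2n-2$. Removing it from a connected component leaves a connected dense
subset. Over the smooth real curves, the tori $T$ form an open, closed and connected subset
of the fixed set. So they are exactly the regular fibers of $Z$. If $n$ is even, $\Lambda$ is a
free $\bbZ[\sigma]$-module by the proof of Lemma \ref{lem:lattice}. Then $T$ is the whole fixed
set in $\Pic^0(C)$, and the fixed set of $\tau$ has no other component than $Z$.

If $B \subset \bbS^n$ is a ball, then $B \setminus \Delta$ is connected. Hence
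$F^{-1}(B \setminus \Delta)$ is connected, and it is dense in $F^{-1}(B)$. Each fiber of $F$ is
a decreasing intersection of closures of such sets, so it is connected. The zero section
gives a Lagrangian section of $F$. We have verified conditions a), b) and d) of Definition
\ref{defn:syz}.

{\it Step 3: nodal curves.} Let $(C,E)$ be a point of $Z$ with $C$ nodal. The set of nodes at
which $E$ is not locally free is invariant under $\sigma$, so it has $d = 2r$ elements. Since
$M$ is smooth, (E) shows that $dt_1,\dots,dt_d$ are independent. Thus in suitable holomorphic
coordinates
$$
f = (u_1v_1,\dots,u_dv_d,t_{d+1},\dots,t_n).
$$
The Hamiltonian vectors of $t_{d+1},\dots,t_n$ span a subspace of $\ker df$ of dimension
$n-d$. It lies in the common kernel of the Hessians $q_j = u_jv_j$, which has the same
dimension. So $u_j,v_j$ are linear coordinates on the reduced symplectic space.

The linear Hamiltonian vector field of $q_i$ preserves every $q_j$. A linear vector field
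which preserves $u_jv_j$ multiplies $u_j$ and $v_j$ by opposite constants. Hence the $d$
independent Hamiltonian vector fields of the $q_i$ span the algebra of all fields
$\sum c_j(u_j\partial_{u_j} - v_j\partial_{v_j})$, which is a Cartan subalgebra.

The involution $\tau$ exchanges the smoothing parameters of two conjugate nodes, up to units
and complex conjugation. So it exchanges the corresponding coordinate planes. The real part of
the sum of these two planes is a copy of $\bbC^2$, on which the real Cartan subalgebra acts by
$(u,v) \mapsto (cu,-cv)$, $c \in \bbC$. This is a focus-focus block. Thus our point is
nondegenerate of focus-focus type, with corank $2r$. In particular condition c) holds.

{\it Step 4: the first Chern class.} Let $R \subset Y$ be the set of sheaves which are not
locally free. By (D) and Lemma \ref{lem:Delta}, $\dim R \leq (n-2) + (n-1)$. On
$Y \setminus R$, the bundle $\ker dF \cong F^*T^*\bbS^n$ is an orientable Lagrangian subbundle
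of $TY$, and $TY$ is its complexification. So $c_1(Y)$ vanishes on $Y \setminus R$. Since
$H^2(Y,Y \setminus R;\bbZ) \cong H_{2n-2}(R;\bbZ) = 0$, we get $c_1(Y) = 0$. $\diamondsuit$

\section{Fundamental group and holonomy}
\label{section:holonomy}

\begin{lem}
\label{lem:pi1}
The inclusion of a regular fiber induces a surjection
$$
\Lambda^\pm/(1 \pm \sigma)\Lambda \to \pi_1(Y^\pm).
$$
\end{lem}

{\it Proof}. The regular part of $Y^\pm$ is a torus bundle with a section, and its complement
has codimension at least 2. So $\pi_1(Y^\pm)$ is generated by loops in one fiber and loops in
the section. The latter are contractible, because the section extends to $\bbS^n$. Hence
$\Lambda^\pm$ maps onto $\pi_1(Y^\pm)$, which is therefore Abelian. It remains to show that every
class $\chi \in H^1(Y^\pm,\bbR/\bbZ)$ vanishes on $(1 \pm \sigma)\Lambda$.

Consider the total space of our family of curves,
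$$
\cC = \{(b,p) \in \bbS^n \times S : p \in C_b\}, \qquad \pi : \cC \to \bbS^n .
$$
By (A), applied to the two distinct points $p$ and $\sigma p$, the evaluation map
$V_\bbR \to H_p$ is onto. So $\cC$ is an $\bbS^{n-2}$-bundle over $S$. For $n=3$ its Euler
class is $\pm c_1(H)$, which is primitive. In all cases $H_1(\cC,\bbZ) = 0$. Moreover
$H^2(\bbS^n,\bbR/\bbZ) = 0$ and the curves are connected, so the Leray spectral sequence gives
\begin{equation}
\label{eqn:leray}
H^0(\bbS^n, R^1\pi_*(\bbR/\bbZ)) = 0 .
\end{equation}

Over a small ball $B \subset \bbS^n$ choose a section $s$ of $\pi$ which passes through smooth
points of the curves. Let $I_p$ be the ideal sheaf of a point $p \in C_b$, and put
$$
\alpha^+(p) = I_p \otimes I_{\sigma p} \otimes \cO(s + \sigma s), \qquad
\alpha^-(p) = I_p \otimes I_{\sigma p}^\vee \otimes \cO(s - \sigma s).
$$
Since $p \neq \sigma p$, at each point of $C_b$ at most one factor is not invertible. So these
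sheaves are torsion-free of rank 1 and degree 0, and by (D) they depend continuously on
$(b,p)$, even at singular points $p$. The sheaf $\alpha^\pm(p)$ is fixed by $\sigma_\pm$, and
$\alpha^\pm(s) = \cO$. As $\pi^{-1}(B)$ is connected, we obtain a continuous map
$\alpha^\pm : \pi^{-1}(B) \to Y^\pm$.

The smooth locus of each $C_b$ is connected. Hence the restriction of $\alpha^\pm$ to $C_b$ does
not depend on $s$ up to homotopy. It follows that the local classes $(\alpha^\pm)^*\chi$ define
a global section of $R^1\pi_*(\bbR/\bbZ)$, which is zero by (\ref{eqn:leray}). On a smooth curve,
$\alpha^\pm$ induces the map $-(1 \pm \sigma) : \Lambda \to \Lambda^\pm$ in homology. So $\chi$
vanishes on the image of this map. $\diamondsuit$

\begin{lem}
\label{lem:cover}
For $Y^-$, the surjection of Lemma \ref{lem:pi1} is an isomorphism.
\end{lem}

{\it Proof}. By Lemma \ref{lem:lattice} we may assume that $n$ is odd, and it suffices to find
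a nontrivial double cover of $Y^-$. For $(C,E) \in Z^-$ we have $\bar E \cong E^\vee$. The sheaf
$E$ is simple, so the pairings $\psi : E \otimes \bar E \to \cO_C$ form a complex line.
Conjugating a pairing by $\sigma$ and exchanging its two arguments is an antilinear involution
of this line. Its fixed points, the Hermitian pairings, form a real line. An automorphism
$\lambda \in \bbC^*$ of $E$ multiplies $\psi$ by $|\lambda|^2$. So the two rays of nonzero
Hermitian pairings depend only on the isomorphism class of $E$. Universal sheaves exist
locally on $M$, so these rays form a double cover of $Z^-$, which we pull back to $Y^-$.

Let $C$ be smooth. A flat unitary line bundle on $K = C/\sigma$ pulls back to a line bundle $E$
of degree 0 on $C$, with a flat metric $(\, ,)$ and an involutive lift $\hat\sigma$ of $\sigma$.
Then $\psi(a,a') = (a,\hat\sigma a')$ is a Hermitian pairing. As $n$ is odd, $K$ is the
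connected sum of an orientable surface and a Klein bottle. So $w_1(K)$ is the reduction of an
integral class $c$. The characters $\exp(\pi i t c)$, $0 \leq t \leq 1$, pull back to a loop in
$T^-$. The lift of this loop to the double cover goes from $(\cO,\psi = 1)$ to
$(\cO,\psi = -1)$. Hence the cover is nontrivial. $\diamondsuit$ \\

{\it Proof of Theorem \ref{thm:main}}. Put $X^+ = Y^+$, and let $X^-$ be the universal cover of
$Y^-$. Part b) follows from Lemmas \ref{lem:lattice} and \ref{lem:pi1}. By Lemma
\ref{lem:cover}, the regular fibers of $X^\pm$ are connected tori with homology lattices
\begin{equation}
\label{eqn:lattices}
L^+ = \Lambda^+, \qquad L^- = (1-\sigma)\Lambda .
\end{equation}
The singular fibers of $X^-$ are connected by the argument of Step 2 above, and the section
lifts to $X^-$. So both maps $F^\pm : X^\pm \to \bbS^n$ are analytic SYZ systems.

Let $X$ be one of the two manifolds, and let $\tilde X$ be its universal cover, which is
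compact. We have $c_1(X) = 0$ in integral cohomology and $b_1(X) = 0$, so the canonical bundle
of $X$ is trivial. By the Beauville-Bogomolov theorem \cite{BeDec}, $\tilde X$ with a Ricci-flat
K\"ahler metric is a product of compact K\"ahler manifolds with holonomy $SU(m)$ or $Sp(m)$.

We claim that there is only one factor. Suppose that $\tilde X = X_1 \times X_2$, with complex
dimensions $n_1,n_2 < n$. By the hard Lefschetz theorem, each class in $H^n(X_i,\bbR)$ is the
product of a K\"ahler class and a class of degree $n-2 > 0$. By the K\"unneth formula,
$H^n(\tilde X,\bbR)$ is then spanned by products of classes of positive degree. So every map
$\bbS^n \to \tilde X$ induces zero on $H^n$. But the section of $F$ lifts to $\tilde X$, and its
composition with the projection to $\bbS^n$ is the identity. This is a contradiction.

If $n$ is odd, the holonomy of $\tilde X$ is therefore $SU(n)$. If $n$ is even, we still have
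to exclude $Sp(n/2)$, in which case $\chi(\cO_{\tilde X})$ would be $n/2+1 \geq 3$. Here
$\tilde X = Y^\pm$ is a double cover of $Z = Z^\pm$, and $Z$ is the whole fixed set of the
involution $\tau = \sigma_\pm$ of $(M,J)$. Following Beauville \cite{BeInv}, we apply the
holomorphic Lefschetz formula to $\tau$. The cohomology of the structure sheaf of $(M,J)$ has
the basis $\bar\Omega_J^{\,j}$, $0 \leq j \leq n$, on which $\tau$ acts by $(-1)^j$. The normal
bundle of $Z$ is its cotangent bundle, and $\tau$ acts on it by $-1$. Denoting by $\xi_i$ the
Chern roots of $TZ$, we get
$$
1 = \sum_{j=0}^n (-1)^j = \int_Z \prod_{i=1}^n \frac{\xi_i}{(1-e^{-\xi_i})(1+e^{\xi_i})}
= \int_Z \prod_{i=1}^n \frac{\xi_i}{2\sinh \xi_i} = \hat A(Z).
$$
Since $c_1(Z)$ is torsion, $\hat A(Z) = \chi(\cO_Z)$. Thus $\chi(\cO_{\tilde X}) = 2$, and the
holonomy of $\tilde X$ is $SU(n)$ in this case too.

The canonical bundle of $X$ being trivial, the holonomy of $X$ is exactly $SU(n)$. As
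$n \geq 3$, there are no nonzero holomorphic 2-forms on $X$, and so $X$ is projective by
Kodaira's embedding theorem. $\diamondsuit$

\section{Duality and the Legendre transform}
\label{section:duality}

{\it Proof of Theorem \ref{thm:dual}}. a) We use the lattices (\ref{eqn:lattices}). For
$\gamma \in L^+$ and $\gamma' \in \Lambda$ we have
$\langle \gamma,\sigma\gamma' \rangle = -\langle \gamma,\gamma' \rangle$. Therefore
$$
\tfrac12 \langle \gamma,(1-\sigma)\gamma' \rangle = \langle \gamma,\gamma' \rangle .
$$
The map $1-\sigma$ identifies $\Lambda/\Lambda^+$ with $L^-$. Since $\Lambda^+$ is a primitive
isotropic sublattice of rank $n$ of the unimodular lattice $\Lambda$, the intersection form
identifies $\Lambda/\Lambda^+$ with the dual of $\Lambda^+$. So $\frac12\langle\, ,\rangle$ is a
perfect pairing between $L^+$ and $L^-$. It is monodromy-invariant, because the intersection form is.

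b) We return to the normalization $\sigma_\pm^*\Omega = \pm\bar\Omega$. A tangent vector $v$
to $\bbS^n$ at $b \notin \Delta$ gives a holomorphic 1-form $\eta_v$ on $\Pic^0(C_b)$, obtained
by contracting $\Omega$ with any lift of $v$. We can regard $\eta_v$ as a holomorphic 1-form on
$C_b$ with the same periods.

Let $(\alpha_i)$ and $(\beta_i)$ be dual bases of $L^+$ and $L^-$, so that
$$
\langle \alpha_i,\alpha_j \rangle = \langle \beta_i,\beta_j \rangle = 0, \qquad
\langle \alpha_i,\beta_j \rangle = 2\delta_{ij}.
$$
The form $\Omega$ restricts to $\omega^+$ on $Z^+$ and to $\sqrt{-1}\,\omega^-$ on $Z^-$. The
cycle $\alpha_i$ is represented by a loop in $Z^+$, and $v$ can be lifted tangentially to
$Z^+$. The same holds for $\beta_i$ and $Z^-$. By the definition of action variables,
$$
\oint_{\alpha_i} \eta_v = dx_i(v), \qquad \oint_{\beta_i} \eta_v = \sqrt{-1}\, dy_i(v).
$$
Taking $v = \partial/\partial x_j$, we see that $\sqrt{-1}\,(\partial y_i/\partial x_j)$ is the
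normalized period matrix of $C_b$ with respect to the cycles $\alpha_i,\beta_i$. By Riemann's
bilinear relations, $(\partial y_i/\partial x_j)$ is symmetric and positive definite. So it is
the Hessian of a local analytic function $\varphi$ with $y_i = \partial\varphi/\partial x_i$.
Finally, $\sum dx_i\,dy_i$ does not depend on the choice of dual bases. $\diamondsuit$

\section{Focus-focus and degenerate singularities}
\label{section:singularities}

{\it Proof of Theorem \ref{thm:sing}}. a) The first statement is Step 3 of the proof of
Proposition \ref{prop:system}. Let $b \in \Delta \setminus \Delta'$, and let $p$ and $\sigma p$ be
the two nodes of $C_b$. As in Step 3, their smoothing parameters are independent on $\bbP^n$.
We can choose them to be complex conjugate on $\bbR\bbP^n$. Then the parameter $t$ of $p$ is a
submersion from a neighborhood of $b$ in $\bbS^n$ to $\bbC$, and $\Delta$ is its zero set.
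Along a small loop around $\Delta$ the two parameters turn in opposite directions. By the
Picard-Lefschetz formula, the monodromy on $\Lambda$ is
$$
\gamma \mapsto \gamma + \langle \gamma,\delta \rangle \delta
- \langle \gamma,\sigma\delta \rangle \sigma\delta
$$
for one orientation of the loop. For $\gamma \in \Lambda^\pm$ we have
$\langle \gamma,\sigma\delta \rangle = \mp \langle \gamma,\delta \rangle$, which gives
(\ref{eqn:monodromy}).

b) Let $g = 0$ be an equation of the singularity. Choose $N$ such that $g$ is
$N$-determined and the Jacobian ideal of $g$ contains all germs of order greater than $N$.
Fix a point $p \in S$, local coordinates at $p$, and a local trivialization of $H$. If $n$ is
large, (A) shows that $V$ maps onto the $N$-jets at the two points $p$ and $\sigma p$. Taking
real parts, we see that $V_\bbR$ maps onto the $N$-jets at $p$. Choose a real section with the
same $N$-jet as $g$, and let $b \in \bbS^n$ be the corresponding point. The curve $C_b$ has the
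given singularity at $p$.

The germs at $p$ of the nearby real curves define a classifying map from a neighborhood of $b$
to the base of the semiuniversal deformation of the singularity. Its differential is the map
from $V_\bbR/\bbR b$ to the Tjurina algebra, which is onto. So the classifying map is a real
submersion. Hence each small loop in the complement of the discriminant of the semiuniversal
deformation lifts to a small loop near $b$. After a perturbation the lift avoids $\Delta$,
which has codimension at least 2. Let $\tilde W$ be the first homology of the Milnor fiber at
$p$. We conclude that the loops in $\bbS^n \setminus \Delta$ near $b$ act on $\tilde W$ through
the full monodromy group of the singularity.

The map $\tilde W \to L^\pm$, $\gamma \mapsto \gamma \pm \sigma\gamma$, commutes with the
monodromy along these loops. For $\gamma,\gamma' \in \tilde W$ the cycle $\sigma\gamma$ lies near
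$\sigma p$ and does not meet $\gamma'$, so that
$\langle \gamma \pm \sigma\gamma,\gamma' \rangle = \langle \gamma,\gamma' \rangle$. Thus the kernel
of our map lies in the radical of $\tilde W$. Its image is an invariant sublattice of $L^\pm$
which has $W$ as an equivariant quotient. $\diamondsuit$

\section{Some final remarks}
\label{section:remarks}

\subsection{The Ricci-flat form}

The K\"ahler metric used above is induced from $M$, and we do not claim that it is Ricci-flat.
Let $\omega_0$ be the Ricci-flat K\"ahler form in the same class. Both forms are analytic, and
by elliptic regularity so is the coexact primitive of their difference. Moser's argument along
the segment between them gives an analytic diffeomorphism which takes one form to the other.
So $(X^\pm,\omega_0)$ carries an analytic SYZ system as well.

\subsection{Degenerate singularities}

In two degrees of freedom, Zung \cite{ZungII} showed that degenerate focus-focus singularities
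are topologically the same as nondegenerate ones. Theorem \ref{thm:sing} shows that no short
list of this kind can describe the higher-corank singularities of analytic SYZ systems in all
dimensions: their local monodromy is at least as varied as that of plane curve singularities.
A related example, an $A_2$ singularity of a mechanical system with three degrees of freedom,
was recently studied in \cite{EGMS}.

\subsection{What is not proved}

Our results concern the symplectic and affine part of the SYZ conjecture. We do not show that
the fibers are special Lagrangian, or that $\varphi$ solves a Monge-Amp\`ere equation. In view
of \cite{Joyce} one should not expect the first property for a generic metric. We have not
compared the Hodge numbers of $X^+$ and $X^-$. Arinkin's autoduality of compactified Jacobians
\cite{Arinkin}, which includes the singular fibers of $f$, seems a natural tool for this.
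Finally, the construction gives particular Calabi-Yau manifolds, and says nothing about the
quintic threefold.

\begin{thebibliography}{99}

\bibitem{AIK} A. Altman, A. Iarrobino and S. Kleiman, \emph{Irreducibility of the compactified
Jacobian}, in Real and complex singularities (Oslo, 1976), Sijthoff and Noordhoff, 1977, 1--12.

\bibitem{AlKl} A. Altman and S. Kleiman, \emph{Compactifying the Picard scheme}, Adv. Math.
\textbf{35} (1980), 50--112.

\bibitem{Arinkin} D. Arinkin, \emph{Autoduality of compactified Jacobians for curves with plane
singularities}, J. Algebraic Geom. \textbf{22} (2013), 363--388.

\bibitem{BaSc} D. Baraglia and L. Schaposnik, \emph{Higgs bundles and $(A,B,A)$-branes}, Comm.
Math. Phys. \textbf{331} (2014), 1271--1300.

\bibitem{BeDec} A. Beauville, \emph{Vari\'et\'es k\"ahleriennes dont la premi\`ere classe de Chern
est nulle}, J. Differential Geom. \textbf{18} (1983), 755--782.

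\bibitem{BeK3} A. Beauville, \emph{Syst\`emes hamiltoniens compl\`etement int\'egrables associ\'es
aux surfaces K3}, Sympos. Math. \textbf{32} (1991), 25--31.

\bibitem{BeInv} A. Beauville, \emph{Antisymplectic involutions of holomorphic symplectic
manifolds}, J. Topol. \textbf{4} (2011), 300--304.

\bibitem{CKV} S. Casalaina-Martin, J. Kass and F. Viviani, \emph{The local structure of
compactified Jacobians}, Proc. London Math. Soc. \textbf{110} (2015), 510--542.

\bibitem{CBM} R. Casta\~no-Bernard and D. Matessi, \emph{Lagrangian 3-torus fibrations},
J. Differential Geom. \textbf{81} (2009), 483--573.

\bibitem{DeSe} T. Dedieu and E. Sernesi, \emph{Equigeneric and equisingular families of curves on
surfaces}, Publ. Mat. \textbf{61} (2017), 175--212.

\bibitem{EGMS} K. Efstathiou, G. J. Gutierrez-Guillen, P. Marde\v{s}i\'c and D. Sugny,
\emph{Hamiltonian monodromy in a Tavis-Cummings system with an $A_2$ singularity},
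arXiv:2604.14835.

\bibitem{EvMa} J. D. Evans and M. Mauri, \emph{Constructing local models for Lagrangian torus
fibrations}, arXiv:1905.09229.

\bibitem{FJM} E. Franco, M. Jardim and G. Menet, \emph{Brane involutions on irreducible
holomorphic symplectic manifolds}, Kyoto J. Math. \textbf{59} (2019), 195--235.

\bibitem{Gross} M. Gross, \emph{Topological mirror symmetry}, Invent. Math. \textbf{144} (2001),
75--137.

\bibitem{Hitchin} N. Hitchin, \emph{The moduli space of special Lagrangian submanifolds}, Ann.
Scuola Norm. Sup. Pisa \textbf{25} (1997), 503--515.

\bibitem{Huy} D. Huybrechts, \emph{Lectures on K3 surfaces}, Cambridge University Press, 2016.

\bibitem{Joyce} D. Joyce, \emph{Singularities of special Lagrangian fibrations and the SYZ
conjecture}, Comm. Anal. Geom. \textbf{11} (2003), 859--907.

\bibitem{KhRa} V. Kharlamov and R. R\u{a}sdeaconu, \emph{Counting real rational curves on K3
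surfaces}, Int. Math. Res. Not. (2015), 5436--5455.

\bibitem{Knutsen} A. L. Knutsen, \emph{On $k$th-order embeddings of K3 surfaces and Enriques
surfaces}, Manuscripta Math. \textbf{104} (2001), 211--237.

\bibitem{Mukai} S. Mukai, \emph{Symplectic structure of the moduli space of sheaves on an abelian
or K3 surface}, Invent. Math. \textbf{77} (1984), 101--116.

\bibitem{Nikulin} V. V. Nikulin, \emph{Integral symmetric bilinear forms and some of their
applications}, Math. USSR Izv. \textbf{14} (1980), 103--167.

\bibitem{OgSc} K. Oguiso and S. Schr\"oer, \emph{Enriques manifolds}, J. Reine Angew. Math.
\textbf{661} (2011), 215--235.

\bibitem{Ruan} W.-D. Ruan, \emph{Lagrangian torus fibration of quintic Calabi-Yau hypersurfaces,
II}, J. Symplectic Geom. \textbf{1} (2002), 435--521.

\bibitem{Sacca} G. Sacc\`a, \emph{Relative compactified Jacobians of linear systems on Enriques
surfaces}, Trans. Amer. Math. Soc. \textbf{371} (2019), 7791--7843.

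\bibitem{SYZ} A. Strominger, S.-T. Yau and E. Zaslow, \emph{Mirror symmetry is T-duality},
Nuclear Phys. B \textbf{479} (1996), 243--259.

\bibitem{Yoshioka} K. Yoshioka, \emph{Moduli spaces of stable sheaves on abelian surfaces}, Math.
Ann. \textbf{321} (2001), 817--884.

\bibitem{ZungI} N. T. Zung, \emph{A note on focus-focus singularities}, Differential Geom. Appl.
\textbf{7} (1997), 123--130.

\bibitem{ZungII} N. T. Zung, \emph{Another note on focus-focus singularities}, Lett. Math. Phys.
\textbf{60} (2002), 87--99.

\end{thebibliography}

\end{document}
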